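\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathcal H}
\newcommand{\ka}{\kappa}
\newcommand{\La}{\Lambda}
\newcommand{\ov}{\overline}

\begin{document}

\title[Asymptotics for data in the Szeg\H o class]
{On the asymptotics of Schur parameters and nonlinear waves for data in the Szeg\H o class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $q$ be a square summable two-sided sequence of Schur parameters, or a square integrable potential on the line. Its reflection coefficient $r$ satisfies the Szeg\H o condition
$$\int\log(1-|r|^2)\,dm>-\infty .$$
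The Schur flow and the defocusing Ablowitz--Ladik, NLS and mKdV equations multiply $r$ by an oscillating exponential. We find the long-time asymptotics of $q$ in the $L^2$ norm with no other assumption on the data. In particular, every $L^2$ solution of the defocusing cubic NLS on the line scatters after a phase correction. The classical logarithmic correction fails for generic data.
\end{abstract}

\maketitle

\section{Introduction}

Let $\sigma$ be a probability measure on the unit circle, with Schur parameters $\gamma_n$ and orthonormal polynomials $\phi_n$. By Szeg\H o's theorem \cite{Si},
\begin{equation}\label{sz}
\int\log\sigma'\,dm=\sum_n\log(1-|\gamma_n|^2),
\end{equation}
and $\sigma$ is in the Szeg\H o class when this number is finite.

Many asymptotic formulas are proved for smooth data, although their leading terms make sense in the whole Szeg\H o class. Which of them stay true there? Denisov and Kupin \cite{DK} showed that the formula for the entropy integrals $\int|\phi_n|^2\log|\phi_n|\,d\sigma$ does not: point masses, which \eqref{sz} hardly notices, can make these integrals grow almost like $\sqrt n$. Steklov's condition does not restore that formula \cite{ADT}, and the pointwise asymptotics of $\phi_n$ also fails in the Szeg\H o class \cite{D26}.

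We study this question for the Zakharov--Manakov formula \cite{ZM}, which describes the Schur parameters, and their continuous analogs, after a long evolution under an integrable flow. We show that it survives in full generality once its phase is suitably modified.

Let $X=\Z$ or $X=\R$, and let $dx$ be the counting or the Lebesgue measure. The dual group $X^*=\R/2\pi\Z$ or $\R$ carries the measure $dm=dk/2\pi$, and $\hat q(k)=\int q(x)e^{-ikx}dx$. We write $q\in(S)$ if $q\in L^2(X)$ and, in the case $X=\Z$, $|q|<1$. Put
$$
E(q)=-\sum_x\log(1-|q(x)|^2)\quad(X=\Z),\qquad E(q)=\|q\|_2^2\quad(X=\R),
$$
$$
N(x,k)=\begin{pmatrix}0&q(x)e^{-ikx}\\ \ov{q(x)}e^{ikx}&0\end{pmatrix}.
$$
Suppose that $q$ has compact support. If $X=\Z$, let $G(k)$ be the product of the matrices $(1-|q(x)|^2)^{-1/2}(I+N(x,k))$, with $x$ increasing from left to right. If $X=\R$, let $G(k)$ be the value at $+\infty$ of the solution to $G'=GN$, $G(-\infty)=I$. For real $k$,
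$$
G=\begin{pmatrix}a&b\\ \bar b&\bar a\end{pmatrix},\qquad |a|^2-|b|^2=1 .
$$
For instance, if $q(j+1)=\bar\gamma_j$ for $0\le j<n$ and $q=0$ elsewhere, then $a+\bar b=\phi_n^*(e^{ik})$ in the convention of \cite{DK}.

The definition extends to all $q\in(S)$, see section \ref{s2}. The function $a$ is analytic and has no zeroes in the upper half-plane $\C_+$. The \emph{reflection coefficient} $r=b/a$ satisfies the following form of \eqref{sz}:
\begin{equation}\label{sum}
E(q)=\int_{X^*}2\pi\nu\,dm,\qquad \nu=-\frac1{2\pi}\log(1-|r|^2)=\frac1\pi\log|a| .
\end{equation}
Each of the equations below replaces $r$ by $e^{-it\La}r$:
\begin{align}
&\dot q_n=(1-|q_n|^2)(q_{n+1}-q_{n-1}),&&\La=-2\sin k,\label{schur}\\
&i\dot q_n+(1-|q_n|^2)(q_{n+1}+q_{n-1})=0,&&\La=-2\cos k,\label{al}\\
&iu_t+u_{xx}=2|u|^2u,&&\La=k^2,\label{nls}\\
&u_t+u_{xxx}=6|u|^2u_x,&&\La=-k^3.\label{mkdv}
\end{align}
They are the Schur flow and the defocusing Ablowitz--Ladik, NLS and mKdV equations.

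Their long-time asymptotics is known for localized data. Its \cite{Its} introduced the local model built from parabolic cylinder functions, and Deift and Zhou created the nonlinear steepest descent method \cite{DZ93}. They treated \eqref{nls} when $u_0,u_0',xu_0\in L^2$ \cite{DZ03}. See \cite{Do} for general phases $\La$ and \cite{Ya} for \eqref{al}. Weights $|x|^s$ with $s>1/2$ were reached in \cite{HN} for small data and in \cite{CP}, which deals with the focusing sign. In all these works the data are integrable. For $L^2$ data there are space-time estimates \cite{IT} and bounds on Sobolev norms \cite{BD}, but we know of no description of the asymptotic profile. In that class $r$ is merely measurable, $\sup|r|$ can equal $1$, the Lax operator can have singular spectrum, and $r$ does not even determine $q$ \cite{VY,TT}.

Let $D_\mu$ be the parabolic cylinder function, $H_\mu(\zeta)=e^{\zeta^2/4}D_\mu(\zeta)$, and
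$$
\chi(\nu)=e^{\pi\nu/2}\,\Gamma(1+i\nu)\exp\bigl(-2i\arg H_{i\nu}(e^{-i\pi/4})\bigr).
$$
We will see that $H_{i\nu}(e^{-i\pi/4})\ne0$. Define the \emph{profile}
$$
w=r\,\chi(\nu)\ \text{ where }\La''>0,\qquad w=r\,\ov{\chi(\nu)}\ \text{ where }\La''<0 .
$$
Since $|\Gamma(1+i\nu)|^2=\pi\nu/\sinh\pi\nu$, we have $|w|^2=2\pi\nu$.

Given a family $q_t\in(S)$, let $a_{t,x}$ be the function $a$ of the restriction of $q_t$ to $[x,\infty)$. The \emph{phase correction} is
\begin{equation}\label{gauge}
\Omega_t(k)=\exp\Bigl(2i\arg a_{t,\,t\La'(k)}\bigl(k+i|t\La''(k)|^{-1/2}\bigr)\Bigr).
\end{equation}

\begin{theorem}\label{t1}
Let $\La\in C^2(X^*)$ be real, with $\La''\neq0$ a.e. Let $q_t\in(S)$, $t>0$, be any family with reflection coefficients $e^{-it\La}r$. Then
\begin{equation}\label{main}
\ov{\Omega_t}\,e^{it\La}\,\hat q_t\to w\quad\text{in }L^2(X^*),\qquad t\to\infty .
\end{equation}
In particular, $|\hat q_t|^2\to-\log(1-|r|^2)$ in $L^1(X^*)$. Moreover, if $\hat\psi_t=e^{it\La}\hat q_t$, then
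\begin{equation}\label{loc}
\int_{|x|>\varepsilon\sqrt t}|\psi_t|^2dx\to0\quad\text{for every }\varepsilon>0 .
\end{equation}
\end{theorem}

The theorem applies to every solution of \eqref{schur}--\eqref{mkdv} with data in $(S)$, see corollary \ref{c1}. The limit $w$ is computed from the initial data. The correction $\Omega_t$, like the one in \cite{HN}, is a functional of the solution. The second part of the next theorem shows that it cannot be replaced by the classical one.

\begin{theorem}\label{t2}
{\rm(i)} For every $u_0\in L^2(\R)$, the solution of \eqref{nls} satisfies
$$
\Bigl\|u(t,x)-\frac{e^{ix^2/4t}}{\sqrt{4\pi it}}\,(\Omega_tw)\Bigl(\frac x{2t}\Bigr)\Bigr\|_{L^2(dx)}\to0,\qquad t\to\infty .
$$
{\rm(ii)} Let $s\ge0$. Consider the data $u_0\in H^s(\R)$ for which this holds with $\Omega_tw$ replaced by $W\exp(-\frac{i}{2\pi}|W|^2\log t)$ for some $W\in L^2(\R)$. They form a meager subset of $H^s(\R)$.
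\end{theorem}

The proof of theorem \ref{t1} uses no contour deformation. We rescale near a typical frequency, take a weak limit, and show that every such limit is the parabolic cylinder model. These limits account for all of \eqref{sum}, so the convergence is strong. Combining a sum rule with semicontinuity is an idea familiar from Killip and Simon \cite{KS}. Rescaling at a typical spectral point is used in the study of universality \cite{ELS}. Part (ii) of theorem \ref{t2} comes from a logarithmic divergence of phases akin to that in \cite{MTT,D26}.

We write $A\lesssim B$ if $A\le CB$ with a constant $C$, and $A\simeq B$ if also $B\lesssim A$. Convergence in measure is always understood on bounded sets.

\section{Preliminaries and Main lemma}\label{s2}

We first collect some standard facts. See \cite{TT} for $X=\Z$ and \cite{D06,BD} for $X=\R$.

\begin{itemize}
\item For $q\in(S)$, the matrices $G$ of the truncations $q1_{[-n,n]}$ converge in measure, and this defines $G$. The functions $a$ also converge in $\C_+$. Their limit is the outer function with boundary modulus $(1-|r|^2)^{-1/2}$ and $a(i\infty)>0$. (For $X=\Z$, it is an outer function of $e^{iz}$.) Thus $|a|\ge1$ in $\C_+$, and $|r|$ determines $a$. The identity \eqref{sum} holds. Convergence of $q$ in $L^2$ implies convergence of $r$ in measure.

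\item Fix $x\in\R$. Let $G_-,G_+$ correspond to the restrictions of $q$ to $(-\infty,x)$ and $[x,\infty)$. Then $G=G_-G_+$. The functions
$$
f_+=e^{-ikx}\,\bar b_+/a_+,\qquad f_-=e^{ikx}\,b_-/a_-
$$
extend analytically to $\C_+$, where $|f_\pm|\le1$ and
\begin{equation}\label{fac}
a=a_-a_+(1+f_-f_+).
\end{equation}

\item For $z\in\C_+$, the Jost solutions
$$
U(x,z)=a_+\binom{1}{-e^{izx}f_+},\qquad V(x,z)=a_-\binom{e^{-izx}f_-}{1}
$$
satisfy, for $X=\R$ and $X=\Z$ respectively,
\begin{equation}\label{ode}
Y'=NY,\qquad Y(x+1)=\frac{(I+N)Y(x)}{\sqrt{1-|q(x)|^2}} .
\end{equation}
\end{itemize}

We need three consequences. Put $Y^\#=(\bar Y_2,\bar Y_1)^T$. Formula \eqref{fac} and the first row of $G_-=GG_+^{-1}$ give
\begin{equation}\label{jump}
\det(U,V)=a\ \text{ in }\C_+,\qquad V/a=rU+U^\#\ \text{ a.e. on }\R .
\end{equation}

Next,
\begin{equation}\label{ric}
|f_+(x,z)|\le2\int_{s\ge x}e^{-(s-x)\operatorname{Im}z}|q(s)|\,ds .
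\end{equation}
For $X=\R$, this follows by integrating $(e^{izx}f_+)'=e^{izx}(qf_+^2-\bar q)$. For $X=\Z$, we have Schur's algorithm
$$
f_+(n)=\frac{\ov{q(n)}+e^{iz}f_+(n+1)}{1+q(n)e^{iz}f_+(n+1)},
$$
so $|f_+(n)|\le|q(n)|+|e^{iz}f_+(n+1)|$, and we iterate.

Finally, let $\HH$ be the Hardy space $H^2(\mathbb D)$ transplanted conformally to $\C_+$. It is a closed subspace of $L^2(\R,dk/(1+k^2))$.

\begin{lemma}\label{l1}
Suppose that $|f_+(x,i\eta)|\le1/2$ for some $\eta>0$. Then
$$
U_1/a,\qquad e^{-izx}U_2/a,\qquad e^{izx}V_1/a,\qquad V_2/a
$$
belong to $\HH$, with norms bounded in terms of $\eta$ only.
\end{lemma}

\begin{proof}
Let $f=f_-f_+$. By \eqref{fac}, $U_1/a=1/(a_-(1+f))$, which is in the Smirnov class. On the real line,
$$
\Bigl|\frac{U_1}a\Bigr|^2=\frac{1-|f_-|^2}{|1+f|^2}\le\frac{1-|f|^2}{|1+f|^2}=\operatorname{Re}\frac{1-f}{1+f}.
$$
The last function is nonnegative and harmonic in $\C_+$. So the Poisson integral of its boundary values at $i\eta$ is at most its value there, which is at most $3$. The same argument applies to $V_2/a$. The other two functions are obtained by multiplying these by $-f_+$ and $f_-$.
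\end{proof}

\begin{remark}
The singular part of the measure representing this harmonic function is simply discarded. This is why point masses, which drive the example in \cite{DK}, do no harm here.
\end{remark}

We now describe the local model. It is classical \cite{Its,DZ93}, and we include the computation to fix the constants.

\begin{lemma}\label{l2}
Let $|a_0|\ge1$, $|r_0|^2=1-|a_0|^{-2}$, and $\nu=\pi^{-1}\log|a_0|$. Put
$$
Q^\circ(y)=\beta e^{iy^2/2},\qquad \sqrt{2\pi i}\;\beta=r_0\,e^{\pi\nu/2}\,\Gamma(1+i\nu).
$$
The system $Y'=NY$ with potential $Q^\circ$ has solutions $U^\circ(y,\ka)$, $V^\circ(y,\ka)$, entire in $\ka$, with the following properties:
\begin{enumerate}
\item \eqref{jump} holds with $a=a_0$ and $r=r_0e^{-i\ka^2/2}$;
\item for each $y$, the functions $U_1^\circ$, $e^{-i\ka y}U_2^\circ$, $e^{i\ka y}V_1^\circ$, $V_2^\circ$ are bounded in $\C_+$;
\item $|U_1^\circ|\ge1$ in $\C_+$, and $e^{-i\ka y}U^\circ_2\to0$ as $\ka\to i\infty$;
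\item $U_1^\circ(0,i)=e^{\pi\nu/4}H_{i\nu}(e^{-i\pi/4})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Note that $|\beta|^2=\nu$. With $\zeta=e^{i\pi/4}(y-\ka)$ and $\lambda=a_0/|a_0|$, set
$$
U^\circ=e^{\pi\nu/4}\binom{H_{i\nu}(\zeta)}{e^{3\pi i/4}\,\bar\beta\, e^{i\ka y-iy^2/2}H_{i\nu-1}(\zeta)},\qquad
V^\circ=\lambda\binom{-\ov{U_2^\circ(-y,-\bar\ka)}}{\ov{U_1^\circ(-y,-\bar\ka)}} .
$$
We use the standard properties of $D_\mu$ from \cite[Ch.~12]{NIST}. The identities $H_\mu'=\mu H_{\mu-1}$ and $H_{\mu-1}'=\zeta H_{\mu-1}-H_\mu$ show that $U^\circ$ is a solution. So is $V^\circ$, because $Q^\circ$ is even.

If $\operatorname{Im}\ka\ge0$, then $-3\pi/4\le\arg\zeta\le\pi/4$. For $\arg\zeta\ge-\pi/2$ we have $H_\mu(\zeta)=\zeta^\mu(1+O(\zeta^{-2}))$ as $\zeta\to\infty$. In the rest of the sector there is an additional term $O(e^{\zeta^2/2}\zeta^{-\mu-1})$, and $|e^{\zeta^2/2}|\le1$ there. This gives (2) and the limit in (3).

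The quantity $|U_1^\circ|^2-|e^{-i\ka y}U_2^\circ|^2$ tends to $1$ as $y\to+\infty$, and its $y$-derivative is $-2\operatorname{Im}\ka\,|e^{-i\ka y}U_2^\circ|^2$. Hence it is at least $1$ in $\C_+$ and equals $1$ for real $\ka$. This completes (3), and (4) is immediate.

For real $\ka$ we now have $\det(U^\circ,U^{\circ\#})=1$. Therefore $V^\circ=bU^\circ+aU^{\circ\#}$, where $a=\det(U^\circ,V^\circ)$ and $b=\det(V^\circ,U^{\circ\#})$ do not depend on $y$. At $y=\ka$ we have $U^\circ=(c_1,c_2e^{i\ka^2/2})^T$ with constants $c_1,c_2$, so
$$
a=\lambda(|c_1|^2+|c_2|^2),\qquad b=-2\lambda\,\ov{c_1c_2}\,e^{-i\ka^2/2}.
$$
The value $H_\mu(0)=2^{\mu/2}\sqrt\pi/\Gamma(\frac{1-\mu}2)$ and the duplication formula give
$$
-2\,\ov{c_1c_2}=\frac{\sqrt{2\pi i}\;\beta\, e^{\pi\nu/2}}{\Gamma(1+i\nu)}=r_0|a_0| .
$$
Since $|c_1|^2-|c_2|^2=1$, we get $|c_1|^2+|c_2|^2=|a_0|$. Thus $a=a_0$ and $b/a=r_0e^{-i\ka^2/2}$. The determinant identity extends to $\C_+$ by analyticity.
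\end{proof}

We will rescale potentials. For $k,x_0\in\R$, $h>0$ and $|\lambda|=1$, let
\begin{equation}\label{resc}
Q(y)=\lambda h^{-1}e^{-ikx}q(x),\qquad x=x_0+y/h .
\end{equation}
If $X=\Z$, then $Q$ lives on a lattice of mesh $h$. In that case $dy$ means $h$ times the counting measure, and the matrix factors are $(1-|hQ|^2)^{-1/2}(I+hN)$. A potential on $\R$ is said to have mesh $0$. Everything above applies to $Q$. The definitions give
\begin{equation}\label{cov}
\begin{gathered}
a_Q(\ka)=a(k+h\ka),\qquad r_Q(\ka)=\lambda e^{ih\ka x_0}r(k+h\ka),\\
\hat Q(\ka)=\lambda e^{ih\ka x_0}\hat q(k+h\ka),
\end{gathered}
\end{equation}
and the same formulas hold for the restrictions to half-lines.

The key step is the following rigidity statement. It assumes no bound on $\|Q_n\|_2$.

\begin{lemma}[Main lemma]\label{l3}
Let $Q_n$ be potentials of the form \eqref{resc}, with meshes $d_n\to0$ and scattering data $a_n,r_n$. Let $a_0,r_0,\nu$ be as in lemma \ref{l2}. Suppose that
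$$
\sup_n\int\frac{|Q_n(y)|^2}{1+y^2}\,dy<\infty,
$$
and that $a_n\to a_0$ and $r_n\to r_0e^{-i\ka^2/2}$ in measure on $\R$. Let $S_n$ be the value at $\ka=i$ of the function $a$ of $Q_n1_{[0,\infty)}$. Then, for every Schwartz function $p$,
$$
\frac{\ov{S_n}}{S_n}\int Q_n\,p\,dy\to\frac{r_0\chi(\nu)}{\sqrt{2\pi i}}\int_\R e^{iy^2/2}p(y)\,dy .
$$
\end{lemma}

\begin{proof}
It suffices to prove this along a subsequence of any given subsequence. So we may assume that the measures $Q_n\,dy$ converge weakly on compact sets to $Q\,dy$, where $Q\in L^2(\R,dy/(1+y^2))$. The weighted bound then gives $\int Q_np\to\int Qp$. Let $U^n,V^n$ be the Jost solutions of $Q_n$.

{\bf First step: the limit.} By \eqref{ric} and the Cauchy--Schwarz inequality,
\begin{equation}\label{small}
|f_+^n(y,i\eta)|\le C_y\,(\eta^{-1}+d_n)^{1/2},\qquad \eta\ge1 .
\end{equation}
Hence, for each $y$, the four functions of lemma \ref{l1} are bounded in $\HH$ for large $n$. The functions $1/a_n$ are analytic and bounded by $1$, and their boundary values converge in measure. So $a_n\to a_0$ in $\C_+$. Passing to a subsequence, we may assume that $U^n(0,\ka)$ and $V^n(0,\ka)$ converge for all $\ka\in\C_+$.

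Fix such a $\ka$, and let $Y^n$ be $U^n$ or $V^n$. By \eqref{ode} and Gronwall's inequality, on each compact interval the $Y^n$ are uniformly bounded and
$$
|Y^n(y)-Y^n(y')|\lesssim(|y-y'|+d_n)^{1/2},\qquad Y^n(y)=Y^n(0)+\int_0^yN_nY^n+o(1).
$$
The error appears only on a lattice. It comes from the scalar factors, and is controlled by $\sum|d_nQ_n|^2=O(d_n)$, the sum being taken over that interval. By the Arzel\`a--Ascoli argument and uniqueness for the limiting integral equation, $U^n$ and $V^n$ converge for all $y$. Their limits $U,V$ solve $Y'=NY$ with potential $Q$.

Now fix $y$. A bounded sequence in $\HH$ that converges pointwise converges weakly. Thus
$$
U_1,\quad e^{-i\ka y}U_2,\quad e^{i\ka y}V_1,\quad V_2\ \in\ \HH,
$$
and the boundary values of $U^n/a_n$, $V^n/a_n$ converge weakly in $L^2(d\ka/(1+\ka^2))$ to those of $U/a_0$, $V/a_0$. Write the second relation in \eqref{jump} as
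$$
\frac1{\bar a_n}\,\frac{V^n}{a_n}=\frac{r_na_n}{\bar a_n}\,\frac{U^n}{a_n}+\Bigl(\frac{U^n}{a_n}\Bigr)^{\#}.
$$
The coefficients are bounded by $1$ and converge in measure, so we can pass to the weak limit. We conclude that $U,V$ satisfy \eqref{jump} with $a=a_0$ and $r=r_0e^{-i\ka^2/2}$. Also, $|U_1|\ge1$ in $\C_+$, and \eqref{small} gives
\begin{equation}\label{inf}
e^{-i\ka y}U_2/U_1\to0,\qquad\ka\to i\infty .
\end{equation}

{\bf Second step: comparison with the model.} Keep $y$ fixed and put
$$
M=\begin{pmatrix}U_1&e^{i\ka y}V_1/a_0\\ e^{-i\ka y}U_2&V_2/a_0\end{pmatrix}.
$$
Define $M^\circ$ in the same way from lemma \ref{l2}. Both matrices have determinant $1$, and $M^\circ$ is bounded in $\C_+$. So the entries of $K=M(M^\circ)^{-1}$ belong to $\HH$.

Let $\Delta=\operatorname{diag}(e^{i\ka y/2},e^{-i\ka y/2})$. On the real line, \eqref{jump} says that
$$
M=\Delta\,(U,U^\#)\begin{pmatrix}1&r\\0&1\end{pmatrix}\Delta^{-1},
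$$
and the same holds for $M^\circ$ with the same $r$. Therefore
$$
K=\Delta\,(U,U^\#)\,(U^\circ,U^{\circ\#})^{-1}\Delta^{-1}.
$$
Each factor has the form $\bigl(\begin{smallmatrix}\alpha&\bar\delta\\ \delta&\bar\alpha\end{smallmatrix}\bigr)$, and this form is preserved under multiplication. Hence $K_{22}=\ov{K_{11}}$ and $K_{12}=\ov{K_{21}}$ a.e. on $\R$. A function in $H^2(\mathbb D)$ whose conjugate is also in $H^2(\mathbb D)$ is constant. So $K$ does not depend on $\ka$.

Divide the first column of $M=KM^\circ$ by $U_1^\circ$ and let $\ka\to i\infty$. By lemma \ref{l2}(3) the result tends to $(K_{11},K_{21})^T$, and \eqref{inf} forces $K_{21}=0$. Since $\det K=1$, we obtain
$$
U_1=\omega(y)\,U_1^\circ,\qquad U_2=\ov{\omega(y)}\,U_2^\circ,\qquad|\omega(y)|=1 .
$$

{\bf Third step: the potential.} The function $\omega=U_1/U_1^\circ$ is locally absolutely continuous. The equations for $U_1$ and $U_1^\circ$ give
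$$
\omega'=(\bar\omega Q-\omega Q^\circ)\,e^{-i\ka y}U_2^\circ/U_1^\circ\quad\text{for a.e. }y .
$$
Letting $\ka\to i\infty$ along a sequence, we see that $\omega$ is constant. The equations for $U_2$ and $U_2^\circ$ then give $Q=\omega^2Q^\circ$. Finally,
$$
S_n=U_1^n(0,i)\to\omega\, e^{\pi\nu/4}H_{i\nu}(e^{-i\pi/4})\ne0 .
$$
The factor $\omega^2$ cancels in the limit of $(\ov{S_n}/S_n)\int Q_np$, and the lemma follows from the definitions of $\beta$ and $\chi$.
\end{proof}

\section{Proofs of the theorems and some corollaries}

\noindent{\it Proof of theorem \ref{t1}.}
All $q_t$ have the same function $a$. Put $F_t=e^{it\La}\hat q_t$. By \eqref{sum},
\begin{equation}\label{budget}
\|F_t\|_2^2=\|q_t\|_2^2\le E(q_t)=\|w\|_2^2 .
\end{equation}
Take an even $g_0\in C_c^\infty(\R)$ with $g_0\ge0$ and $\int g_0=1$, and let $g=g_0*g_0$. Then $0\le\hat g\le1$, and $\sup_{|x|\ge\varepsilon}\hat g(x)<1$ for every $\varepsilon>0$. Consider the averages
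$$
A_t(k)=\int_\R F_t(k+s/\sqrt t)\,g(s)\,ds .
$$

{\bf First step: $\ov{\Omega_t}A_t\to w$ in measure.} The set $\{\La''\ne0\}$ is open and has full measure. So it is enough to work on a compact interval $J$ inside it. We may assume that $\La''>0$ on $J$. Indeed, passing to $\bar q_t$ replaces $\La(k)$ by $-\La(-k)$, and replaces each of $r,A_t,\Omega_t,w$ by its complex conjugate evaluated at $-k$.

For $k\in J$, let $Q_{t,k}$ be the rescaling \eqref{resc} of $q_t$ with
$$
h=(t\La''(k))^{-1/2}\simeq t^{-1/2},\qquad x_0=t\La'(k),\qquad\lambda=e^{it\La(k)} .
$$
Put $\theta(\ka)=t\bigl(\La(k+h\ka)-\La(k)-h\ka\La'(k)\bigr)$. By \eqref{cov}, the scattering data and the Fourier transform of $Q_{t,k}$ are
\begin{equation}\label{data}
a(k+h\ka),\qquad e^{-i\theta(\ka)}r(k+h\ka),\qquad e^{-i\theta(\ka)}F_t(k+h\ka).
\end{equation}
As $t\to\infty$, $\theta\to\ka^2/2$ in $C^2$ on compact sets, uniformly in $k\in J$.

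Introduce
\begin{align*}
I_t(k)&=\int\frac{|Q_{t,k}(y)|^2}{1+y^2}\,dy\ \lesssim\ \sqrt t\int\frac{|q_t(x)|^2\,dx}{1+(x-t\La'(k))^2/t},\\
R_t(k)&=\int_\R\Bigl(\Bigl|\frac1{a(k+h\ka)}-\frac1{a(k)}\Bigr|+|r(k+h\ka)-r(k)|\Bigr)\frac{d\ka}{1+\ka^2}.
\end{align*}
Since $\La''$ is bounded below on $J$, Fubini's theorem gives $\int_JI_t\,dk\lesssim\|q_t\|_2^2\lesssim1$. Replacing $h$ by $t^{-1/2}$ changes $R_t$ by at most a constant factor. The functions $1/a$ and $r$ are bounded, so continuity of translations in $L^1_{\rm loc}$ gives $\delta_t:=\int_JR_t\,dk\to0$. Let
$$
J_{t,L}=\{k\in J:\ |a(k)|\le L,\ I_t(k)\le L,\ R_t(k)\le L\delta_t\},
$$
where we discard the null set on which $|r|^2=1-|a|^{-2}$ fails. By Chebyshev's inequality, $|J\setminus J_{t,L}|\to0$ as $L\to\infty$, uniformly in $t$. It is therefore enough to show that, for fixed $L$,
\begin{equation}\label{seq}
\ov{\Omega_{t_n}(k_n)}\,A_{t_n}(k_n)-w(k_n)\to0\quad\text{if }t_n\to\infty,\ k_n\in J_{t_n,L}.
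\end{equation}

Passing to a subsequence, assume that $k_n$ converges, $a(k_n)\to a_0$ and $r(k_n)\to r_0$. Then $w(k_n)\to w_0=r_0\chi(\pi^{-1}\log|a_0|)$. By \eqref{data} and the definition of $J_{t,L}$, the potentials $Q_n=Q_{t_n,k_n}$ satisfy the assumptions of lemma \ref{l3}. By \eqref{gauge}, $\Omega_{t_n}(k_n)=S_n/\ov{S_n}$.

Let $\mu_n=\La''(k_n)^{-1/2}$ and $g_n(\ka)=\mu_ng(\mu_n\ka)$. Then
$$
A_{t_n}(k_n)=\int\hat Q_n\,e^{i\theta_n}g_n\,d\ka=\int Q_n\,p_n\,dy,\qquad p_n=(e^{i\theta_n}g_n)^\wedge .
$$
The functions $e^{i\theta_n}g_n$ are supported in a fixed interval. They converge in $C^2$ to $e^{i\ka^2/2}g_\infty$, where $g_\infty\in C_c^\infty$ and $\int g_\infty=1$. Let $p$ be the Fourier transform of this limit. Then $\sup_y(1+y^2)|p_n-p|\to0$, so $\int Q_n(p_n-p)\,dy\to0$. The Fourier transform of $e^{iy^2/2}$ is $\sqrt{2\pi i}\,e^{-i\ka^2/2}$, and lemma \ref{l3} yields
$$
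\ov{\Omega_{t_n}(k_n)}\,A_{t_n}(k_n)\to\frac{w_0}{\sqrt{2\pi i}}\int e^{iy^2/2}p\,dy=w_0\int g_\infty\,d\ka=w_0 .
$$
This proves \eqref{seq}.

{\bf Second step: strong convergence.} By \eqref{budget}, $\|A_t\|_2\le\|F_t\|_2\le\|w\|_2$. A bounded family in $L^2$ that converges in measure converges weakly. Since the norms do not exceed that of the limit, $\ov{\Omega_t}A_t\to w$ in $L^2$. In particular, $\|F_t\|_2^2-\|A_t\|_2^2\to0$.

The function $A_t$ is the Fourier transform of $\hat g(x/\sqrt t)\,\psi_t(x)$. Hence
$$
\int\bigl(1-\hat g(x/\sqrt t)^2\bigr)|\psi_t(x)|^2dx\to0,
$$
which gives \eqref{loc}. Since $(1-\hat g)^2\le1-\hat g^2$, it also gives $\|F_t-A_t\|_2\to0$, and \eqref{main} follows.\hfill$\Box$

\begin{corollary}\label{c1}
The conclusions of theorem \ref{t1} hold for the solution of each of the equations \eqref{schur}--\eqref{mkdv} with arbitrary initial data in $(S)$.
\end{corollary}

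\begin{proof}
Each equation defines a global flow on $(S)$ that is continuous in the $L^2$ norm. For \eqref{nls} and \eqref{mkdv}, this flow is the continuous extension of the flow on Schwartz functions \cite{Ts,HKV}. The lattice equations are locally Lipschitz in $\ell^2$ and conserve $E$. The law $r\mapsto e^{-it\La}r$ is classical for smooth, rapidly decaying data \cite{AS}. It extends to $(S)$ because $r$ depends continuously on $q$.
\end{proof}

\noindent{\it Proof of theorem \ref{t2}.}
Put $\tilde F_t(k)=\sqrt{4\pi it}\,e^{-itk^2}u(t,2tk)$. The map $u(t)\mapsto\tilde F_t$ is an isometry from $L^2(dx)$ to $L^2(dm)$. We have $u(t)=e^{it\partial_x^2}\psi_t$, so the formula for the free propagator shows that $\tilde F_t$ is the Fourier transform of $e^{ix^2/4t}\psi_t$. By \eqref{loc}, $\|\tilde F_t-F_t\|_2\to0$, and (i) follows from \eqref{main}.

For (ii), let $Z_t(u_0)=t^{i\nu}\tilde F_t$. For fixed $t$, this is a continuous map on $L^2$. If $u_0$ has the property in (ii), then $|W|^2=2\pi\nu$ by (i), so $Z_t(u_0)\to W$. Hence $u_0$ belongs to one of the closed sets
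$$
\mathcal K_T=\{u_0\in H^s:\ \|Z_t(u_0)-Z_T(u_0)\|_2\le\|u_0\|_2/4\ \text{ for all }t\ge T\},\quad T\in\mathbb N .
$$
We show that $\mathcal K_T$ has empty interior.

For Schwartz data, the Zakharov--Manakov formula holds \cite{DZ03}. In our normalization, it says that $Z_t(u_0)$ converges pointwise to
\begin{equation}\label{zm}
Z(u_0)=2^{-i\nu}\,r\,e^{\pi\nu/2}\,\Gamma(1+i\nu)\,e^{2i\mathcal L\nu},\qquad
\mathcal L\nu(k)=\int_0^\infty\nu'(k+\tau)\log\tau\,d\tau .
\end{equation}
All these functions have norm $\|u_0\|_2$, so the convergence holds in $L^2$ as well.

Suppose that $\mathcal K_T$ has an interior point. Then it has one of the form $u_0\in C_c^\infty$, $u_0\ne0$. Fix $v\in C_c^\infty$, $v\ne0$, and $B>0$. Put
$$
u_n=u_0+\varepsilon v(\cdot-n),\qquad \varepsilon=B/\log n .
$$
Then $u_n\to u_0$ in $H^s$, so $u_n\in\mathcal K_T$ for large $n$. Since $Z_T$ is continuous,
\begin{equation}\label{half}
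\limsup_n\|Z(u_n)-Z(u_0)\|_2\le\|u_0\|_2/2 .
\end{equation}

Let $a_\varepsilon,b_\varepsilon$ be the data of $\varepsilon v$. In the Schwartz topology, $\bar b_\varepsilon/a_\varepsilon=\varepsilon\ov{\hat v}+O(\varepsilon^2)$ and $\log|a_\varepsilon|=O(\varepsilon^2)$. For large $n$, formula \eqref{fac} gives $a_n=a\,a_\varepsilon\,(1+re^{ink}\,\bar b_\varepsilon/a_\varepsilon)$. Therefore
$$
\nu_n-\nu=\varepsilon\operatorname{Re}(\rho e^{ink})+e_n,\qquad\rho=r\,\ov{\hat v}/\pi,
$$
where $\|e_n\|_1+\|e_n\|_\infty+\|e_n'\|_\infty/n=O(\varepsilon^2)$.

For a Schwartz function $f$, writing $\log\tau=\log(n\tau)-\log n$ and integrating by parts gives
$$
\mathcal Lf(k)=f(k)\log n+\int_0^{1/n}f'(k+\tau)\log(n\tau)\,d\tau-\int_{1/n}^\infty f(k+\tau)\frac{d\tau}\tau .
$$
Thus $\mathcal Le_n=O(\varepsilon^2\log n)$. For $f=\rho e^{ink}$, both integrals are $O(1)$, the second one after another integration by parts. Consequently,
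$$
\mathcal L\nu_n-\mathcal L\nu=B\operatorname{Re}(\rho e^{ink})+o(1)
$$
uniformly in $k$. The product of the other factors in \eqref{zm} converges in measure, and its norm $\|u_n\|_2$ tends to $\|u_0\|_2$. So it converges in $L^2$. Expanding $\exp(2iB\operatorname{Re}(\rho e^{ink}))$ in powers of $e^{ink}$ and using the Riemann--Lebesgue lemma, we get
$$
\langle Z(u_n),Z(u_0)\rangle\to\int2\pi\nu\,J_0(2B|\rho|)\,dm,
$$
where $J_0$ is the Bessel function. Since $\hat v$ is entire, $\rho\ne0$ a.e. on $\{\nu\ne0\}$. The integral therefore tends to $0$ as $B\to\infty$. For large $B$ we obtain $\lim_n\|Z(u_n)-Z(u_0)\|_2>\|u_0\|_2$, which contradicts \eqref{half}.\hfill$\Box$

\medskip
The last corollary says that the Szeg\H o integral is transported with the group velocity.

\begin{corollary}\label{c2}
Under the assumptions of theorem \ref{t1}, for every $c\in\R$,
$$
E\bigl(q_t1_{[ct,\infty)}\bigr)\to-\int_{\{\La'>c\}}\log(1-|r|^2)\,dm .
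$$
In particular, if $X=\Z$ and $\sigma_{t,c}$ is the measure on the circle whose Schur parameters are $\ov{q_t(n)}$, $n\ge ct$, then
$$
\int\log\sigma_{t,c}'\,dm\to\int_{\{\La'>c\}}\log(1-|r|^2)\,dm .
$$
\end{corollary}

\begin{proof}
Fix $s\in\R$. By \eqref{loc}, $\|F_t(\cdot-s/t)-F_t\|_2\to0$. Together with \eqref{main}, this gives
\begin{align*}
\int e^{isx/t}|q_t|^2dx&=\int e^{it(\La(k)-\La(k-s/t))}F_t(k-s/t)\,\ov{F_t(k)}\,dm\\
&\to\int e^{is\La'}|w|^2dm .
\end{align*}
By L\'evy's continuity theorem, the distribution of $x/t$ under $|q_t|^2dx$ converges weakly to that of $\La'$ under $|w|^2dm$. The latter has no atoms, since $\La''\ne0$ a.e. This proves the claim for $X=\R$.

For $X=\Z$, the terms $-\log(1-|q_t(n)|^2)-|q_t(n)|^2$ are nonnegative. Their sum is $\|w\|_2^2-\|q_t\|_2^2$, which tends to $0$ by \eqref{main}. This gives the first formula, and \eqref{sz} gives the second.
\end{proof}

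Two questions remain open here. One is to find the weakest condition on the data under which $\Omega_t$ can be replaced by an explicit expression in $r$. The other is whether lemma \ref{l3}, combined with the sum rules of \cite{KS}, yields a resolution into solitons and radiation for all square summable data of the Toda and KdV equations.

\end{document}
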